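\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{MainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\renewcommand{\O}{\mathcal O}
\renewcommand{\k}{\Bbbk}
\newcommand{\Si}{\mathfrak S}
\newcommand{\Al}{\mathfrak A}
\newcommand{\0}{{\bar 0}}
\newcommand{\1}{{\bar 1}}
\newcommand{\bi}{{\boldsymbol i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}

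\begin{document}

\title[Schur algebras and $2$-blocks of alternating groups]{Generalized Schur algebras and $2$-blocks of alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a local description of all $2$-blocks of alternating groups of positive defect, over the ring of integers of the unramified quadratic extension of $\Q_2$. A block of weight $d$ is derived equivalent to an explicit double cover of the generalized Schur algebra of the group ring $\Z\Si_2$, and a RoCK block is Morita equivalent to it. The proof rests on a rigidity theorem for graded deformations of a Turner double.
\end{abstract}

\maketitle

\section{Introduction}

Let $\O=\Z_2[\omega]$, where $\omega$ is a primitive cube root of unity, and let $\Z\Si_2=\Z\oplus\Z g$. For $n\geq d\geq 1$, consider the generalized Schur algebra
$$
T(n,d):=T^{\Z\Si_2}_{\Z}(n,d)\subseteq (M_n(\Z\Si_2)^{\otimes d})^{\Si_d}
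$$
of Kleshchev and Muth \cite{KM}. It is generated by the classical Schur algebra and the elements $\sum_j1^{\otimes j-1}\otimes gy\otimes 1^{\otimes d-j}$ with $y\in M_n(\Z)$. Counting occurrences of $g$ gives it a $\Z/2$-grading, and we set
$$
\widehat T(n,d):=\begin{pmatrix}T(n,d)_\0&T(n,d)_\1\\ T(n,d)_\1&T(n,d)_\0\end{pmatrix}.
$$
This algebra is `local' in the following sense. It is built from $\Si_2$ alone, and one of its idempotent truncations is the group ring of $(\Si_2\wr\Si_d)\cap\Al_{2d}$. For $d\geq2$ this is a $2$-local subgroup of the alternating group $\Al_{2d}$ containing a Sylow $2$-subgroup. We prove that $\widehat T(n,d)_\O$ describes every $2$-block of weight $d$ of every alternating group. The defect groups are non-abelian as soon as $d\geq3$.

For symmetric groups, a description of this kind was conjectured by Turner \cite{T}, extending the abelian defect theorem of Chuang and Kessar \cite{CK}. It was proved by Evseev and Kleshchev \cite{EK2}. The hope that generalized Schur algebras would describe further blocks of finite groups is expressed in \cite{KM}. The theorem of \cite{EK2} concerns an integral KLR algebra, which agrees with the group algebra only modulo $p$. It does not describe the $p$-adic group ring.

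This matters for alternating groups. For odd $p$ one can pass from $\Si_m$ to $\Al_m$ using the sign automorphism, as in the work of Marcus \cite{Ma} and of Boys and Mathas \cite{BM}. Modulo $2$ that automorphism is the identity. For $2$-blocks of alternating groups, Kessar \cite{Ke} proved a Scopes reduction, and Brunat and Gramain \cite{BG} found perfect isometries between blocks of the same weight. We are not aware of an earlier local model for these blocks in arbitrary weight.

Our method is to deform the theorem of \cite{EK2}. After the preliminary Section~\ref{SPre}, we study in Section~\ref{SDef} the Turner double $D(n,d)=T^{\Z[c]/(c^2)}_\Z(n,d)$, graded by $\deg c=1$. Its deformations along a parameter of degree two are all visible:

\begin{MainTheorem}\label{T1}
Let $\k$ be a commutative domain of characteristic $0$ and let $\deg h=2$. Every graded $\k[h]$-free deformation of $D(n,d)_\k$ is the generalized Schur algebra of $\k[h][c]/(c^2-ah)$ for some $a\in\k$.
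\end{MainTheorem}

In Section~\ref{SKLR} we realize $\Z_2\Si_m$ as the fibre at $h=1$ of a graded deformation of a KLR algebra. This follows the method of Brundan and Kleshchev \cite{BK} and Rouquier \cite{R1}; related integral forms appear in \cite{HM,EM}. Since $h$ has even degree, a $\Z/2$-grading survives at $h=1$. Over $\O$, we show that it agrees with the grading by the sign of a permutation up to an inner twist. In Section~\ref{SMain} we deduce:

\begin{MainTheorem}\label{T2}
A block of $\Z_2\Si_m$ of weight $d$ is derived equivalent to $T(n,d)_{\Z_2}$, and is Morita equivalent to it if the block is RoCK. Over $\O$, these equivalences can be chosen to respect the $\Z/2$-gradings.
\end{MainTheorem}

The main result of the paper follows:

\begin{MainTheorem}\label{T3}
Let $n\geq d\geq1$. A block of $\O\Al_m$ of weight $d$ is derived equivalent to $\widehat T(n,d)_\O$. If the block is RoCK, then it is Morita equivalent to $\widehat T(n,d)_\O$.
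\end{MainTheorem}

The ring $\O$ cannot be replaced by $\Z_2$, see Remark~\ref{RField}. Since the theorem holds over $\O$, it also controls ordinary characters. In Section~\ref{SDec} we read off the decomposition matrix of a RoCK $2$-block of $\Al_m$, including the rows and columns which split on restriction from $\Si_m$. It is given by tensor products and by symmetric and exterior squares of Weyl modules.

The scope of these results is limited. They supply one further family of local descriptions, and they use \cite{EK2} as an input. We do not obtain a general analogue of Brou\'e's conjecture for non-abelian defect groups, and we do not show that our equivalences are splendid.

\section{Preliminaries}\label{SPre}

Throughout, $n\geq d\geq 1$. We write $\F=\F_4$ and $\K$ for the residue field and the fraction field of $\O$. A subscript which is a ring denotes extension of scalars. No sign rule is attached to any of our gradings.

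\subsection{Gradings and tilting complexes}
Let $M$ be a torsion-free $\Z_2$-module. Giving a $\Z/2$-grading on $M$ amounts to giving an involution $\eps$ with $\eps\equiv1\pmod 2$: the projections onto the two components are $(1\pm\eps)/2$.

A {\em tilting complex} for an algebra $\La$ is a bounded complex $X$ of finitely generated projective modules such that $\Hom(X,X[i])=0$ for $i\neq0$ in the homotopy category, and $\La$ lies in the thick subcategory generated by $X$. Endomorphisms act on the right. By \cite{Ri}, $\La$ is then derived equivalent to $\End(X)$. If $\La$ is graded, a {\em graded tilting complex} is a complex of graded modules which is tilting once the grading is forgotten. In this case $\End(X)$ is graded.

For a $\Z/2$-graded algebra $\La$, put
$$
\widehat\La:=\begin{pmatrix}\La_\0&\La_\1\\ \La_\1&\La_\0\end{pmatrix}.
$$
Modules over $\widehat\La$ are the same as graded $\La$-modules. The next lemma is a standard device, used for alternating groups in \cite{Ma}.

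\begin{Lemma}\label{LCover}
If $X$ is a $\Z/2$-graded tilting complex for $\La$ and $\Gamma=\End(X)$, then $\widehat\La$ and $\widehat\Gamma$ are derived equivalent. If $X$ is concentrated in one cohomological degree, they are Morita equivalent.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the parity shift. The terms of $X\oplus\Pi X$ are projective as graded modules. This complex has no self-extensions, and its algebra of even endomorphisms is $\widehat\Gamma$. Let $G$ be the right adjoint of the functor which forgets the grading. It is exact, and $GM\cong M\oplus\Pi M$ for graded $M$. Applying $G$, we see that $\La\oplus\Pi\La$ lies in the thick subcategory generated by $X\oplus\Pi X$.
\end{proof}

\subsection{Blocks}\label{SSBlocks}
The blocks of $\Z_2\Si_m$ are labelled by a $2$-core $(r,r-1,\dots,1)$ and a weight $d$, with $m=r(r+1)/2+2d$. The block is {\em RoCK} if $r\geq d-1$. Its defect groups are conjugate to the Sylow $2$-subgroups of $\Si_{2d}$.

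Let $B$ be a block of $\O\Si_m$ of weight $d\geq1$. Its identity is supported on elements of odd order, so $B$ is $\Z/2$-graded by sign. The defect groups contain a transposition, so $B_\0$ is a single block of $\O\Al_m$. We say that $B_\0$ has weight $d$, and that it is RoCK if $B$ is. Every block of $\O\Al_m$ of positive defect arises in this way. As $B_\1$ contains a unit,
\begin{equation}\label{EStrong}
\widehat B\cong M_2(B_\0).
\end{equation}

\subsection{Generalized Schur algebras}\label{SSSchur}
Let $\k$ be a commutative domain of characteristic $0$, and let $A$ be a $\k$-algebra with basis $\{1,c\}$. We write
$$
S^A(n,d):=(M_n(A)^{\otimes d})^{\Si_d},\qquad T^A(n,d):=T^A_\k(n,d),\qquad S(n,d):=S^\k(n,d),
$$
and recall the following facts.

\begin{enumerate}
\item[(S1)] The algebra $S^A(n,d)$ has a basis of orbit sums of tensors in the elements $E_{r,s}$ and $cE_{r,s}$. Multiply each orbit sum by $\prod_{r,s}k_{r,s}!$, where $k_{r,s}$ is the number of its factors equal to $cE_{r,s}$. The resulting elements form a basis of $T^A(n,d)$, and their span does not depend on the choice of $c$ \cite[\S\S3.2, 4.3]{KM}.

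\item[(S2)] The algebra $T^A(n,d)$ is generated by $S(n,d)$ and the elements
$$
[cy]:=\sum_{j=1}^d1^{\otimes j-1}\otimes cy\otimes1^{\otimes d-j}\qquad(y\in M_n(\k)),
$$
by \cite[Theorem 2]{KM}.

\item[(S3)] Let $\xi\in S(n,d)$ be the idempotent of weight $(1^d,0^{n-d})$. Then
$$
\xi T^A(n,d)\xi=A\wr\Si_d,\qquad T^A(n,d)\xi=S^A(n,d)\xi=(A^n)^{\otimes d},
$$
and $S^A(n,d)=\End_{A\wr\Si_d}((A^n)^{\otimes d})$. See \cite[\S5]{EK1} and \cite[\S5.2]{KM}.
\end{enumerate}

By (S1), both algebras commute with base change between domains of characteristic $0$. Also, their bases have the same elements with at most one factor involving $c$. By \cite[\S5.4.2]{KM}, the algebra $D(n,d):=T^{\Z[c]/(c^2)}(n,d)$ is the Turner double of the quiver with one vertex. We grade it by $\deg c=1$.

For $A=\Z\Si_2$, (S3) gives $\xi T(n,d)\xi=\Z[\Si_2\wr\Si_d]$. The even part of this ring is the group ring of $(\Si_2\wr\Si_d)\cap\Al_{2d}$, as claimed in the introduction.

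\section{Deformations of the Turner double}\label{SDef}

In this section $\k$ is a commutative domain of characteristic $0$, and $\deg h=2$. A {\em graded deformation} of a graded $\k$-algebra $D$ is a graded $\k[h]$-algebra $E$, with a finite homogeneous $\k[h]$-basis, together with a graded isomorphism $E/hE\cong D$. By the graded Nakayama lemma, a homogeneous map between graded free $\k[h]$-modules of finite rank is bijective if it is bijective modulo $h$.

Fix a graded deformation $E$ of $D:=D(n,d)_\k$. As $D$ is non-negatively graded and $\deg h=2$, we have
\begin{equation}\label{ELow}
E_j=0\ \ (j<0),\qquad E_0=D_0=S(n,d),\qquad E_1=D_1.
\end{equation}
The last identification is one of $S(n,d)$-bimodules. In particular $\xi\in E$. We first determine $W:=\xi E\xi$ by a Poincar\'e--Birkhoff--Witt argument.

\begin{Lemma}\label{LWreath}
There is $a\in\k$ such that $W\cong A\wr\Si_d$, where $A=\k[h][c]/(c^2-ah)$. The isomorphism reduces modulo $h$ to the identification in {\rm (S3)}.
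\end{Lemma}

\begin{proof}
By (S3) and \eqref{ELow}, $W_0=\k\Si_d$, and $W_1$ has basis $\{c_iw\mid 1\leq i\leq d,\ w\in\Si_d\}$ with $wc_i=c_{w(i)}w$. The kernel of reduction modulo $h$ on $W_2$ is $hW_0$. Hence $c_1^2=ha$ for some $a=\sum a_ww\in\k\Si_d$.

Suppose that $d\geq2$. Then also $[c_1,c_2]=hb$ for some $b=\sum b_ww\in\k\Si_d$. Divide the identity $[c_1^2,c_2]=c_1[c_1,c_2]+[c_1,c_2]c_1$ by $h$. We obtain $[a,c_2]=c_1b+bc_1$ in $W_1$, that is,
$$
a_w(c_{w(2)}-c_2)=b_w(c_1+c_{w(1)})\qquad(w\in\Si_d).
$$
Summing the coefficients of the $c_i$ on each side gives $0=2b_w$. So $b=0$. Conjugating by $\Si_d$, we see that all the $c_i$ commute.

Now $a$ commutes with every $c_i$, since $ha=c_1^2$ does. Thus $a_w(c_{w(i)}-c_i)=0$ for all $i$ and $w$, so $a$ is a scalar. This is also true for $d=1$. Therefore $c_i^2=ah$ for all $i$, and we have a graded homomorphism $A\wr\Si_d\to W$. It is bijective modulo $h$, hence bijective.
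\end{proof}

The following is the precise form of Theorem~\ref{T1}.

\begin{Theorem}\label{TRigid}
With $A$ as in Lemma~\ref{LWreath}, there is an isomorphism of graded $\k[h]$-algebras $E\cong T^A(n,d)$.
\end{Theorem}

\begin{proof}
We have $E_0\xi=(\k^n)^{\otimes d}$, so multiplication gives a map of right $W$-modules
$$
(A^n)^{\otimes d}=(\k^n)^{\otimes d}\otimes_{\k\Si_d}(A\wr\Si_d)\longrightarrow E\xi .
$$
By (S3) it is bijective modulo $h$, hence bijective. The left action of $E$ on $E\xi$ therefore defines a graded homomorphism
$$
\Phi:E\to\End_{A\wr\Si_d}((A^n)^{\otimes d})=S^A(n,d).
$$
Modulo $h$, this is the inclusion of $D$ in $S^{A/hA}(n,d)$. So $\ker\Phi\subseteq hE$. The target has no $h$-torsion, so $\ker\Phi=h\ker\Phi$, and $\Phi$ is injective.

By (S1) and \eqref{ELow}, $\Phi$ is bijective in degrees $0$ and $1$. In these degrees $S^A(n,d)$ coincides with $T^A(n,d)$. By (S2), $T^A(n,d)$ is generated over $\k[h]$ by its components of degrees $0$ and $1$. The same holds for $E$, by (S2) for $D$ and Nakayama's lemma. Hence $\Phi(E)=T^A(n,d)$.
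\end{proof}

\section{A deformed KLR algebra}\label{SKLR}

\subsection{Definition}
Let $I=\{0,1\}$, and let $\al$ be the residue content of a block of $\Z_2\Si_m$. Write $I^\al\subseteq I^m$ for the set of words of content $\al$. Define $R_\al$ to be the $\Z_2[h]$-algebra with generators $e(\bi)$ for $\bi\in I^\al$, $y_1,\dots,y_m$ and $\psi_1,\dots,\psi_{m-1}$, and the following relations.

The $e(\bi)$ are orthogonal idempotents with sum $1$. The $y_r$ commute with them and with each other. The element $\psi_r$ commutes with $y_s$ for $s\neq r,r+1$ and with $\psi_s$ for $|r-s|>1$. Finally, $\psi_re(\bi)=e(s_r\bi)\psi_r$ and
\begin{align*}
(\psi_ry_{r+1}-y_r\psi_r)e(\bi)&=(y_{r+1}\psi_r-\psi_ry_r)e(\bi)=\delta_{i_r,i_{r+1}}e(\bi),\\
\psi_r^2e(\bi)&=(1-\delta_{i_r,i_{r+1}})\big(h-(y_r-y_{r+1})^2\big)e(\bi),\\
(\psi_r\psi_{r+1}\psi_r-\psi_{r+1}\psi_r\psi_{r+1})e(\bi)&=
\begin{cases}(y_r-2y_{r+1}+y_{r+2})e(\bi)&\text{if $i_r=i_{r+2}\neq i_{r+1}$,}\\0&\text{otherwise,}\end{cases}\\
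y_1^{\delta_{i_1,0}}e(\bi)&=0 .
\end{align*}
We grade $R_\al$ by $\deg e(\bi)=0$, $\deg y_r=1$, $\deg h=2$, and $\deg\psi_re(\bi)=-1$ or $1$ according as $i_r=i_{r+1}$ or not. This is half of the usual KLR grading.

The quotient $R_\al/hR_\al$ is the level one cyclotomic KLR algebra over $\Z_2$ with $e=2$. By the Main Theorem of \cite{BK}, $R_\al/(2,h)$ is isomorphic to the block of $\F_2\Si_m$ of content $\al$.

\subsection{The group algebra}
Let $H$ be the degenerate affine Hecke algebra over $\Z_2$, with generators $s_r$ and $x_r$ and the relation $s_rx_{r+1}=x_rs_r+1$. Then $\Z_2\Si_m=H/(x_1)$. Set
$$
P:=\bigoplus_{\bi\in I^m}\Z_2[[x_1-i_1,\dots,x_m-i_m]]\,e(\bi),\qquad \widetilde H:=H\otimes_{\Z_2[x_1,\dots,x_m]}P .
$$
The algebra $\widetilde H$ is a completion of $H$ along a central ideal. The Jucys--Murphy elements have integer eigenvalues, so $\Z_2\Si_m$ is a quotient of $\widetilde H$. The block of content $\al$ is $B_\al:=\sum_{\bi\in I^\al}e(\bi)\Z_2\Si_m$.

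Put $z_r:=x_r-x_{r+1}$. Let $\Si_m$ act on the total ring of fractions of $P$ by permuting variables and idempotents, and denote its simple reflections in the skew group ring by $\si_r$. The usual intertwining elements give an embedding of $\widetilde H$ in this skew group ring, with
$$
s_rz_r+1=\si_r(1-z_r).
$$
If $i_r=i_{r+1}$, then $1-z_r$ is invertible in $Pe(\bi)$. Otherwise $z_r$ is invertible there. Define $\psi_r\in\widetilde H$ by
\begin{equation}\label{EPsi}
\psi_re(\bi):=\begin{cases}
(s_r+1)(1-z_r)^{-1}e(\bi)=(\si_r-1)z_r^{-1}e(\bi)&\text{if $i_r=i_{r+1}$,}\\
(s_rz_r+1)e(\bi)=\si_r(1-z_r)e(\bi)&\text{if $i_r\neq i_{r+1}$.}
\end{cases}
\end{equation}

\begin{Proposition}\label{PIso}
The algebra $R_\al$ is graded free of finite rank over $\Z_2[h]$. There is an isomorphism $R_\al/(h-1)\cong B_\al$ which sends $y_r$ to $x_r$, and sends $e(\bi)$ and $\psi_r$ to the elements with the same names.
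\end{Proposition}

\begin{proof}
The right hand sides of \eqref{EPsi} are the operators of the polynomial representation of a KLR algebra \cite[\S3.2]{R1}. So the relations, other than the last, hold with $h=1$. We record the two in which the parameters enter.

If $i_r\neq i_{r+1}$, then $\psi_r^2e(\bi)=(1+z_r)(1-z_r)e(\bi)$. If $i_r=i_{r+2}\neq i_{r+1}$, then the terms involving $\si_r\si_{r+1}\si_r$ cancel in $(\psi_r\psi_{r+1}\psi_r-\psi_{r+1}\psi_r\psi_{r+1})e(\bi)$. What remains is
$$
\frac{(1-z_{r+1}^2)-(1-z_r^2)}{x_r-x_{r+2}}\,e(\bi)=(x_r-2x_{r+1}+x_{r+2})e(\bi).
$$
The last relation holds in $B_\al$ because $x_1=0$. We thus have a homomorphism $R_\al/(h-1)\to B_\al$. It is surjective, since \eqref{EPsi} can be solved for $s_re(\bi)$.

Let $N$ be the rank of $B_\al$. The graded components of $R_\al$ are finitely generated over $\Z_2$ and vanish in low degrees, and $\dim R_\al/(2,h)=N$. By Nakayama's lemma there is a graded surjection $F\to R_\al$, with $F$ free of rank $N$ over $\Z_2[h]$. The composite $F/(h-1)F\to R_\al/(h-1)\to B_\al$ is surjective, and so bijective by rank. Hence the kernel of $F\to R_\al$ is a graded submodule of $(h-1)F$. Such a submodule is zero. Both assertions follow.
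\end{proof}

\subsection{The sign automorphism}
The block $B_\al$ now has two $\Z/2$-gradings. The grading by sign has involution $\eps$, given by $s_r\mapsto-s_r$. The grading inherited from $R_\al$ has involution $\eps'$, given by
$$
e(\bi)\mapsto e(\bi),\qquad x_r\mapsto-x_r,\qquad\psi_r\mapsto-\psi_r .
$$
We write $\Ad(u)$ for the map $b\mapsto ubu^{-1}$.

\begin{Proposition}\label{PSign}
There is $u\in1+2B_{\al,\O}$ such that $\eps=\Ad(u)\circ\eps'$ and $u\,\eps'(u)=1$.
\end{Proposition}

\begin{proof}
The involution $\eps$ lifts to $\widetilde H$. There it fixes $e(\bi)$ and $s_rz_r+1$, and it sends $x_r$ to $-x_r$. In the skew group ring we therefore have $\eps(\si_r)=\si_r(1-z_r)/(1+z_r)$.

Let $\ell(\bi)$ be the number of pairs $r<s$ with $i_r>i_s$. Define units of $P$ by
$$
v:=\sum_\bi(-1)^{\ell(\bi)}\prod_{\substack{r<s\\ i_r=i_s}}(1+x_r-x_s)\,e(\bi),\qquad
\zeta:=\sum_\bi\prod_{\substack{r<s\\ i_r=i_s}}(1+x_r+x_s)\,e(\bi).
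$$
Then
$$
v\si_rv^{-1}e(\bi)=\begin{cases}\si_r\dfrac{1-z_r}{1+z_r}\,e(\bi)&\text{if $i_r=i_{r+1}$,}\\[2mm]-\si_re(\bi)&\text{if $i_r\neq i_{r+1}$.}\end{cases}
$$
In both cases \eqref{EPsi} gives $\eps(\psi_r)e(\bi)=-v\psi_rv^{-1}e(\bi)$. Thus $\eps=\Ad(v)\circ\eps'$ on $B_\al$.

The element $\zeta$ is $\Si_m$-invariant, hence central, and $\zeta\equiv v\pmod 2$. Let $u_0$ be the image of $v\zeta^{-1}$ in $B_\al$. Then $u_0\in1+2B_\al$ and $\eps=\Ad(u_0)\circ\eps'$.

Since $\eps^2=1$, the element $\kappa:=u_0\eps'(u_0)$ is central. Also $\eps'(\kappa)=u_0^{-1}\kappa u_0=\kappa$. As $\eps'\equiv1\pmod2$ and $u_0\equiv1\pmod 2$, we have $\kappa\equiv u_0^2\equiv1\pmod4$. Write $\kappa=1+4\gamma$, with $\gamma$ central and fixed by $\eps'$.

The centre of $B_\al$ is local with residue field $\F_2$. So $\O[\gamma]$ is a complete local ring, and the polynomial $t^2+t-\gamma$ has a simple root in its residue field $\F_4$. By Hensel's lemma it has a root $w\in\O[\gamma]$. Then $1+2w$ is central, is fixed by $\eps'$, and has square $\kappa$. Take $u:=u_0(1+2w)^{-1}$.
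\end{proof}

\subsection{Tilting complexes}
We use two known results. The first is \cite[Theorem A]{EK2} for $e=2$.

\begin{enumerate}
\item[(A)] If $\al$ is RoCK of weight $d$, then $R_\al/hR_\al$ is graded Morita equivalent to $D(n,d)_{\Z_2}$.
\end{enumerate}

The second is the graded form of the theorem of Chuang and Rouquier \cite{CR}.

\begin{enumerate}
\item[(B)] If $\al$ and $\beta$ have the same weight, then there is a bounded complex of graded $(R_\al,R_\beta)$-bimodules, finitely generated and projective on each side, which induces an equivalence of derived categories.
\end{enumerate}

Here is how (B) follows from the literature over our ground ring. The weights $\La_0-\al$ and $\La_0-\beta$ are conjugate under the affine Weyl group, so it suffices to treat a simple reflection. Cyclotomic KLR algebras, for arbitrary parameters, form an integrable graded $2$-representation \cite[\S\S4,5]{KK}, \cite[\S4]{R2}. Evaluating the Rickard complex in it gives a complex $\Theta$ of bimodules which are projective on each side. Modulo $(2,h)$ this complex is invertible \cite[Theorem 6.4]{CR}, \cite[Theorem 1.3]{V}. The unit and counit for $\Theta$ and its dual are maps between bounded complexes of graded free $\Z_2[h]$-modules of finite rank. They are quasi-isomorphisms modulo $(2,h)$, hence quasi-isomorphisms.

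\begin{Proposition}\label{PTilt}
If $\al$ has weight $d$, then $R_\al$ has a graded tilting complex $X$ such that $\End(X)$ is a graded deformation of $D(n,d)_{\Z_2}$. If $\al$ is RoCK, then $X$ may be taken to be a module.
\end{Proposition}

\begin{proof}
Let $\beta$ be RoCK of weight $d$. By (A), $R_\beta/hR_\beta$ has a graded projective generator with endomorphism algebra $D(n,d)_{\Z_2}$. The grading of $R_\beta$ is bounded below, so homogeneous idempotent matrices lift modulo $h$. We obtain a graded projective generator of $R_\beta$. By Proposition~\ref{PIso}, its endomorphism algebra $E$ is a graded deformation of $D(n,d)_{\Z_2}$. For general $\al$, let $X$ be the image of this generator under the equivalence in (B).

The cited results use the doubled grading, so a priori $X$ is graded by $\frac12\Z$. Its integral and non-integral parts are direct summands. There are no maps between them, since $E$ is graded by $\Z$. As $E$ is indecomposable, one of the two parts is contractible. After a shift we may therefore take $X$ to be graded by $\Z$.
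\end{proof}

\section{Blocks of symmetric and alternating groups}\label{SMain}

Fix a block $B=B_\al$ of $\Z_2\Si_m$ of weight $d\geq1$. For $a\in\Z_2$, let
$$
T_a:=T^{\Z_2[c]/(c^2-a)}(n,d),
$$
with the $\Z/2$-grading in which $c$ is odd. Thus $T_1=T(n,d)_{\Z_2}$.

\begin{Lemma}\label{LSpec}
There are $a\in\Z_2$ and a tilting complex $Y$ for $B$ with $\End(Y)\cong T_a$. The complex $Y_\O$ can be graded compatibly with the sign grading of $B_\O$, in such a way that $\End(Y_\O)\cong T_{a,\O}$ as $\Z/2$-graded algebras. If $B$ is RoCK, then $Y$ may be taken to be a module.
\end{Lemma}

\begin{proof}
Take $X$ as in Proposition~\ref{PTilt}. By Theorem~\ref{TRigid}, $\End(X)\cong T^A(n,d)$ with $A=\Z_2[h][c]/(c^2-ah)$ for some $a$. The endomorphism complex of $X$ is a bounded complex of free $\Z_2[h]$-modules. Its cohomology is free and is concentrated in cohomological degree $0$, so it commutes with base change.

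By Proposition~\ref{PIso}, it follows that $Y:=X/(h-1)X$ is a tilting complex for $B$ with $\End(Y)\cong T_a$. Since $h-1$ is even, $Y$ is $\Z/2$-graded compatibly with $\eps'$, and this isomorphism is graded.

Let $\eps'_Y$ be the involution which defines the grading of $Y_\O$. Take $u$ as in Proposition~\ref{PSign}, and put $\eps_Y(x):=u\,\eps'_Y(x)$. Then $\eps_Y$ commutes with the differential, and
$$
\eps_Y^2=u\,\eps'(u)=1,\qquad\eps_Y\equiv1\pmod2,\qquad\eps_Y(bx)=\eps(b)\eps_Y(x)\quad(b\in B_\O).
$$
So $\eps_Y$ defines a grading compatible with the sign grading. Multiplication by $u$ commutes with all $B_\O$-linear maps. Hence $\eps_Y$ and $\eps'_Y$ induce the same grading on $\End(Y_\O)$.
\end{proof}

\begin{Lemma}\label{LUnit}
The scalar $a$ in Lemma~\ref{LSpec} is the square of a unit of $\Z_2$.
\end{Lemma}

\begin{proof}
The algebra $B_{\Q_2}$ is split semisimple. So the same is true of the derived equivalent algebra $T_{a,\Q_2}$, and of its truncation $C\wr\Si_d$, where $C=\Q_2[c]/(c^2-a)$. The central subalgebra $(C^{\otimes d})^{\Si_d}$ is then a product of copies of $\Q_2$. Multiplication maps it onto $C$. Hence $C\cong\Q_2\times\Q_2$, and $a$ is a square.

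Suppose that $a$ is not a unit, and extend scalars to $\bar\F_2$. Then $T_a$ becomes $D(n,d)_{\bar\F_2}$, with the reduction of its $\Z$-grading. Its simple modules are those of its degree zero part, the Schur algebra. Let $l$ be their number. Each of them can be placed in either parity, so there are $2l$ simple graded modules.

Derived equivalences preserve the number of simple modules. By Lemmas~\ref{LSpec} and~\ref{LCover} and by \eqref{EStrong}, the block $B$ has $l$ simple modules and $B_\0$ has $2l$. By Clifford theory, every simple $B$-module then splits on restriction to $\Al_m$, and so is induced from $\Al_m$. But $B$ has a simple module of height zero. Its vertices are the defect groups, which do not lie in $\Al_m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Write $a=a_0^2$ with $a_0\in\Z_2^\times$. The substitution $c=a_0g$ identifies $\Z_2[c]/(c^2-a)$ with $\Z_2\Si_2$ as a graded algebra. By (S1), it identifies $T_a$ with $T(n,d)_{\Z_2}$. Now apply Lemma~\ref{LSpec}.
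\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Theorem~\ref{T2} and Lemma~\ref{LCover}, $\widehat B_\O$ is derived equivalent to $\widehat T(n,d)_\O$, and is Morita equivalent to it if $B$ is RoCK. By \eqref{EStrong}, $\widehat B_\O$ is Morita equivalent to the block of $\O\Al_m$ covered by $B_\O$.
\end{proof}

\section{Decomposition numbers}\label{SDec}

Write $\De(\la)$ and $L(\la)$ for the Weyl module and the simple module of $GL_n$ over $\F$ with highest weight $\la$. Write $\De(\la)_\K$ for the simple module of that highest weight over $\K$.

\subsection{Simple modules}
Let $A=\Z[t][c]/(c^2-tc)$. The algebra $T^A(n,d)$ specializes to $D(n,d)$ at $t=0$. It specializes to $T(n,d)$ at $t=2$, with $c=1-g$. Hence $T(n,d)_\F\cong D(n,d)_\F$.

The simple $T(n,d)_\F$-modules are therefore the simple modules $L(\nu)$ of $S(n,d)_\F$, for $\nu\vdash d$. The elements $[cy]$ act on them as zero. So $[gy]$ acts in the same way as the element $y$ of the Lie algebra $\mathfrak{gl}_n$. We call $\nu$ {\em even} if all its parts are even.

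\begin{Lemma}\label{LSimple}
The simple graded $T(n,d)_\F$-modules are the following.
\begin{enumerate}
\item[(i)] For each even $\nu$, two modules $L(\nu)^+$ and $L(\nu)^-$. They are $L(\nu)$ placed in parity $\0$ and $\1$, respectively.
\item[(ii)] For each other $\nu$, one module $\widehat L(\nu)$. Both of its components are isomorphic to $L(\nu)$ over $S(n,d)_\F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Schur algebra is even and acts irreducibly on $L(\nu)$. So any grading on $L(\nu)$ is concentrated in one parity. By (S2), such a grading exists exactly when all the $[gy]$ act as zero, that is, when $\mathfrak{gl}_n$ acts as zero. By Steinberg's tensor product theorem, this means that $\nu$ is even.

Let $G$ be the functor in the proof of Lemma~\ref{LCover}. By adjunction, every simple graded module embeds in some $GL(\nu)$. Both components of $GL(\nu)$ are isomorphic to $L(\nu)$ over the Schur algebra. If $\nu$ is even, then $GL(\nu)=L(\nu)^+\oplus L(\nu)^-$. Otherwise $GL(\nu)$ is simple, because a proper non-zero graded submodule would be a graded copy of $L(\nu)$.
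\end{proof}

Since $\K\Si_2=\K\times\K$, we have
$$
T(n,d)_\K=\prod_{j=0}^dS(n,j)_\K\otimes S(n,d-j)_\K .
$$
The subalgebra $S(n,d)_\K$ is embedded by the coproduct, and the grading involution exchanges the two tensor factors. So the simple graded $T(n,d)_\K$-modules are the following.
\begin{itemize}
\item For each unordered pair $\la\neq\mu$ with $|\la|+|\mu|=d$, there is one module. Both of its components restrict to $\De(\la)_\K\otimes\De(\mu)_\K$.
\item For each $\la\vdash d/2$, there is the module $\De(\la)_\K\otimes\De(\la)_\K$, graded by the flip. Its even part is $S^2\De(\la)_\K$ and its odd part is $\La^2\De(\la)_\K$. There is also its parity shift.
\end{itemize}

\subsection{RoCK blocks}
Fix a RoCK $2$-block of $\Al_m$ of weight $d$. Theorem~\ref{T3} labels its irreducible characters as $\chi_{\la,\mu}$ and $\chi_\la^\pm$, following the list above. It labels its irreducible Brauer characters as $\varphi_\nu$ and $\varphi_\nu^\pm$, following Lemma~\ref{LSimple}. Put
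$$
m_{\la,\mu}^\nu:=[\De(\la)\otimes\De(\mu):L(\nu)].
$$

\begin{Theorem}\label{TDec}
Let $\nu\vdash d$ be not even, let $\kappa\vdash d/2$, and let $\epsilon,\epsilon'\in\{\pm\}$. The decomposition numbers of the block are
\begin{align*}
[\chi_{\la,\mu}:\varphi_\nu]&=m^\nu_{\la,\mu},&
[\chi_{\la,\mu}:\varphi^{\epsilon'}_{2\kappa}]&=m^{2\kappa}_{\la,\mu},\\
[\chi^\epsilon_\la:\varphi_\nu]&=\tfrac12m^\nu_{\la,\la},&
[\chi^\epsilon_\la:\varphi^{\epsilon'}_{2\kappa}]&=\tfrac12\big(m^{2\kappa}_{\la,\la}+\epsilon\epsilon'\,[\De(\la):L(\kappa)]\big).
\end{align*}
\end{Theorem}

\begin{proof}
Let $M$ be the reduction of a graded lattice in a simple graded $T(n,d)_\K$-module. By Lemma~\ref{LSimple},
$$
[M:\widehat L(\nu)]=[M_\0:L(\nu)],\quad [M:L(2\kappa)^+]=[M_\0:L(2\kappa)],\quad [M:L(2\kappa)^-]=[M_\1:L(2\kappa)].
$$
The multiplicities on the right are taken over the Schur algebra, so they depend only on formal characters. This gives the first line of the theorem. The formal characters of $S^2\De(\la)_\K$ and $\La^2\De(\la)_\K$ have sum $\operatorname{ch}(\De(\la)\otimes\De(\la))$. Their difference is the character of the Frobenius twist of $\De(\la)$. This gives the second line.
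\end{proof}

The first line also follows by restriction from Turner's formula for symmetric groups \cite{T}. The last formula separates the constituents which are conjugate under $\Si_m$.

\begin{Remark}\label{RField}
The principal $2$-block of $\Al_5$ is RoCK of weight $2$. Theorem~\ref{TDec} recovers the familiar decompositions $1$, $\ 1+2^++2^-$ and $1+2^\pm$ of its characters of degrees $1$, $5$ and $3$. The characters of degree $3$ involve $\sqrt5\notin\Q_2$. On the other hand, the description of the simple graded modules above is valid over $\Q$, so $\widehat T(n,2)_{\Q_2}$ is split. Hence Theorem~\ref{T3} is false over $\Z_2$. The extension to $\O$ is needed for the square root taken in Proposition~\ref{PSign}.
\end{Remark}

\end{document}
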